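\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{utheorem}{Theorem}
\newtheorem{ucorollary}[utheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}

\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Fi{\mathbb{F}}
\newcommand\Af{\mathbb{A}_f}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\T{\mathbb{T}}
\newcommand\Oo{\mathcal{O}}
\newcommand\He{\mathcal{H}}
\newcommand\Kc{\mathcal{K}}
\newcommand\Ec{\mathcal{E}}
\newcommand\F{\mathcal{F}}
\newcommand\Pc{\mathcal{P}}
\newcommand\m{\mathfrak{m}}
\newcommand\g{\mathfrak{g}}
\newcommand\Gd{\widehat{G}}
\newcommand\Ht{\widetilde{H}}
\newcommand\Fl{\mathrm{Fl}}
\DeclareMathOperator\GSp{GSp}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SO{SO}
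\DeclareMathOperator\GSpin{GSpin}
\DeclareMathOperator\Spin{Spin}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\res{res}
\DeclareMathOperator\ev{ev}
\DeclareMathOperator\Wh{Wh}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Bun{Bun}

\title[Flach classes and deformation rings]
{Flach classes and Galois deformation rings: the case of Siegel varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the Whittaker coinvariants of the integral cohomology of the Siegel modular
varieties of any genus and any level prime to $\ell$, at a maximal ideal with large Galois
image and in the Fontaine--Laffaille range. They are a sum of copies of the spin representation
of the universal Galois deformation. This gives a non-minimal $R=\T$ theorem for
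$\GSp_{2g}$, and Ihara's lemma for classes of level one.

The proof uses neither Taylor--Wiles primes nor patching. We let the Hecke algebra act on the
cohomology of the $\Gm$-torsor of the Hodge line bundle. This produces Galois cohomology classes
which generalize those of Flach, and whose existence forces the cohomology to be free.
\end{abstract}

\maketitle

\tableofcontents

The cohomology of modular curves is described by two theorems. The first, due to Eichler,
Shimura and Deligne, identifies the Galois representations that occur in it. The second, due to
Wiles, Taylor--Wiles and Diamond (\cite{W}, \cite{TW}, \cite{D}), is an integral converse. It says
that, after localization at a suitable maximal ideal, the cohomology is free over a universal
deformation ring $R$, which is therefore equal to the Hecke algebra $\T$.

For Siegel varieties, the analogue of the first theorem is approached by computing traces of
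Frobenius and Hecke operators. For the intersection complex of the Baily--Borel compactification,
this computation was made by Morel in \cite{M}. For the resulting Galois representations, see
Kret and Shin \cite{KS}. The present article is about the analogue of the second theorem.

Two strategies were tried for modular curves. The one that succeeded is patching. It has given
theorems at minimal level in genus $2$ (Genestier--Tilouine \cite{GT}, Pilloni \cite{Pi}) and for
orthogonal Shimura varieties (Peng--Whitmore \cite{PW}). At non-minimal level the local deformation
rings are singular. Patching then still proves automorphy (\cite{T1}, \cite{BLGGT}), but does not
by itself give freeness, which is tied to the generalization of Ihara's lemma conjectured by Clozel, Harris
and Taylor (\cite{CHT}, see also \cite{So}). For unitary groups, cases of that conjecture have been
obtained by Yang \cite{Y} and by Boyer \cite{Bo}. The central result of \cite{Bo}, the freeness of
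a patched antispherical module under Taylor--Wiles and further local hypotheses, is the closest
one to ours.

The other strategy is older, and starts from the Galois cohomology classes that Flach \cite{Fl}
built out of modular units on Hecke correspondences. Mazur \cite{Ma} and Weston \cite{We}
organized such classes into a derivation of the Hecke algebra, and used them to compare the
differentials of $R$ with those of $\T$. The problem of deducing $R=\T$ from such a comparison
is the origin of the question of Eisenbud and Mazur on evolutions \cite{EM}.

Here we carry this second strategy to its end, in every genus and at non-minimal level.

\bigskip

Our main tool is a refinement of the congruence relation. Let $X$ be a Siegel variety of genus $g$
and dimension $d$, and let $L\to X$ be the $\Gm$-torsor of the Hodge line bundle. A piece $W$ of
the cohomology of $X$ that lives in degree $d$ contributes $W$ and $W(-1)$ to the cohomology of
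$L$. Let $f$ be a polynomial in the Hecke operators $T_q$ that kills $W$. Then $f$ kills these two
cohomology groups, but it need not kill the complex, and so it defines a class
$$\kappa(f)\in H^1(\Q,\End(W)(1)).$$
Modulo $q$, the correspondence $T_q$ is a sum $C_0+\dots+C_g$, where $C_0$ is the graph of Frobenius.
We show (Proposition \ref{prop:residue}) that the residue of $\kappa(f)$ at $q$ is
$$\pm\frac{\partial f}{\partial T_q}\cdot\sum_{j=0}^g j\,C_j,$$
and that $\sum jC_j$ is essentially the differential of the character of the spin representation at the
Satake parameter.

At a prime $p$ that divides the level, we take for $W$ the Whittaker coinvariants of the
cohomology. They only see the open Bruhat cell of the Hodge--Tate flag variety, and above this cell
$L$ has a canonical section. So the classes $\kappa(f)$ come with trivializations at $p$. This is
what allows us to treat singular local deformation rings.

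\bigskip

Let $V$ be an irreducible algebraic representation of $\GSp_{2g}$, with highest weight
$\lambda_1\geq\dots\geq\lambda_g$ on $\Sp_{2g}$. Let $S$ be a finite set of primes and $\ell$ a
prime not in $S$. We write $r$ for the spin representation of $\GSpin_{2g+1}$. The following is the
main theorem of this article.

\begin{utheorem}\label{th:1}
Suppose that $g\geq 2$ and $\ell>2(\lambda_1+g)+1$. Let $\pi$ be a cuspidal automorphic
representation of $\GSp_{2g}$ over $\Q$ that contributes to the cohomology with coefficients in $V$, is
unramified outside $S$, and is generic at the primes of $S$. Suppose that the standard Galois
representation of $\pi$ modulo $\ell$ has image $\Omega_{2g+1}(k')$ or $\SO_{2g+1}(k')$, for a
finite field $k'$ of characteristic $\ell$.

Then $\pi$ has a Galois representation with values in $\GSpin_{2g+1}$. Let $\bar\rho$ be its
reduction, and let $(R,\rho_R)$ be the universal deformation of $\bar\rho$ that is crystalline of
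weight $V$ at $\ell$, arbitrary at $S$ and unramified elsewhere. Let $W$ be the module of Whittaker coinvariants
of $H^d(X,V)$, taken with integral coefficients and infinite level at $S$, and localized at the
maximal ideal defined by $\pi$. Then:
\begin{itemize}
\item[(i)] $R$ is isomorphic to the Hecke algebra $\T$ of $W$, and it is a reduced complete intersection,
finite and flat over $\Z_\ell$.
\item[(ii)] There is an integer $m\geq 1$ such that $W\simeq(r\circ\rho_R)^{\oplus m}$ as
a Galois module over $R$.
\end{itemize}
\end{utheorem}

The notation is made precise in 2.1. We point out here that Frobenius elements are matched with
Satake parameters exactly at a set of primes of density one, which is the set used to define $\T$,
and up to the central element $-1$ at the other unramified primes. We do not compute $m$. No
condition is imposed on the restrictions of $\bar\rho$ at the primes of $S$, or on these primes
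modulo $\ell$. We know of no earlier freeness theorem over $R$ for the cohomology of Siegel varieties of genus $g\geq3$, even for $S=\emptyset$.

\begin{ucorollary}\label{cor:2}
With these hypotheses, every lift of $\bar\rho$ to $\GSpin_{2g+1}(\overline{\Z}_\ell)$ that is
unramified almost everywhere and crystalline of weight $V$ is attached to a cuspidal representation of $\GSp_{2g}$
that is generic at all finite places. Its spin representation occurs in the intersection cohomology
of a Siegel variety.
\end{ucorollary}

Ihara's lemma is not used in the proof, and we obtain it as a consequence.

\begin{utheorem}\label{th:3}
With the hypotheses of Theorem \ref{th:1}, suppose that $\pi$ has level one, and let $\m$ be its
maximal ideal. Let $S'$ be any finite set of primes different from $\ell$. Then every non-zero class in
$H^d(\mathcal{A}_g,V\otimes\overline{\Fi}_\ell)_\m$ generates a generic representation of
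$\prod_{p\in S'}\GSp_{2g}(\Q_p)$.
\end{utheorem}

The hypothesis on the image of $\bar\rho$ only serves to establish two preliminary facts: the
cohomology is concentrated in the middle degree, and it has the expected shape in characteristic $0$.
Granting these, the absolute irreducibility of $r\circ\bar\rho$ is enough
(Theorem \ref{th:main}). For $g=1$ both facts are classical. So we also get a new proof of Wiles's
theorem, in weights $2,\dots,\ell-1$ and level prime to $\ell$, for \emph{every} irreducible modular $\bar\rho$
and every odd $\ell$. It includes the case where $\bar\rho$ becomes reducible over $\Q(\zeta_\ell)$.

\bigskip

Here is the plan of the article.

Part 1 fixes notation and recalls the congruence relation of Chai and Faltings.

In part 2, we state the general theorem and check its hypotheses in the cases above. We then
describe, by Galois cohomology, the module in which the classes $\kappa(f)$ will lie.

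Part 3 does not depend on the rest. It contains a criterion for freeness.

In part 4, we construct the classes and study them at each prime.

Part 5 contains the proofs of the theorems.

\section{Siegel varieties and their Hecke correspondences}

\subsection{Shimura varieties}

Let $G=\GSp_{2g}$, let $B=TU$ be its upper triangular Borel subgroup, and put $d=g(g+1)/2$. We write
$\Gamma=\mathrm{Gal}(\overline\Q/\Q)$. For a prime $v$, we write $\Gamma_v$, $I_v$ and $F_v$ for
a decomposition group, its inertia group and a geometric Frobenius element. Let $\ell$ be an
odd prime. Let $E$ be a large enough finite extension of $\Q_\ell$, with ring of integers $\Oo$,
uniformizer $\varpi$ and residue field $k$. From now on $V$ is a $G(\Z_\ell)$-stable lattice in an irreducible
algebraic representation of $G_E$.

Let $\widetilde X$ be the Siegel variety of infinite level over $\Q$. It classifies polarized abelian
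schemes $\mathsf A$ of dimension $g$ up to isogeny, with a symplectic similitude between $\Af^{2g}$ and the
adelic Tate module. We fix a finite set $S$ of primes with $\ell\notin S$, and put
$\Q_S=\prod_{p\in S}\Q_p$. We consider the levels $K=K_SK^S$, where $K^S=\prod_{v\notin S}G(\Z_v)$ and $K_S$ is
small enough, and we put $X_K=[\widetilde X/K]$. This is a scheme if $S\neq\emptyset$, and it is the stack
$\mathcal A_g$ if $S=\emptyset$. The lattice $V$ defines a local system on $X_K$.

Let $\He=\bigotimes_{q\notin S\cup\{\ell\}}\He_q$ be the spherical Hecke algebra over $\Oo$. The
operator $T_q\in\He_q$ is $p_{1*}p_2^*$, where $p_1,p_2:Y\to X_K$ are the source and target maps on the moduli
space of isogenies $\mathsf A\to\mathsf A'$ whose kernel is a Lagrangian subgroup of $\mathsf A[q]$.

The dual group is $\Gd=\GSpin_{2g+1}$. Its standard representation and its similitude character
define an \'etale isogeny $\Gd\to\SO_{2g+1}\times\Gm$ over $\Oo$, with kernel $\{\pm1\}$. The spin
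representation $r$ has dimension $2^g$, and its weights $\nu_\epsilon$ are indexed by the
$\epsilon\in\{\pm1\}^g$. We identify $\Lie\Gd$ with a submodule of $\End(r)$. As $\ell$ is odd, the
trace form is perfect on it, so it is an equivariant direct summand.

We normalize the Satake isomorphism $\He_q\simeq\Oo[\Gd]^{\Gd}$ so that $T_q$ is the character of $r$. A
system of eigenvalues $x$ of $\He$ then gives semisimple conjugacy classes $s_q(x)$ in $\Gd$.

\subsection{Whittaker coinvariants}

Let $\Oo'$ be obtained from $\Oo$ by adjoining the $p$-power roots of unity for $p\in S$. Let
$\psi:U(\Q_S)\to\Oo'^\times$ be a character whose restriction to each simple root group of each $U(\Q_p)$ has kernel $\Z_p$.
The functor $H\mapsto(H\otimes\Oo')_{U(\Q_S),\psi}$ is exact on smooth $\Oo[G(\Q_S)]$-modules.

This functor descends to $\Oo$, as in \cite[\S3.1]{EH}. Indeed, $G$ has a cocharacter that pairs to $1$ with
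each simple root. Composing it with the cyclotomic characters gives a homomorphism
$\sigma\mapsto t_\sigma$ from $\mathrm{Gal}(\Oo'/\Oo)$ to $T(\Q_S)$ such that
$\psi(t_\sigma ut_\sigma^{-1})=\sigma\psi(u)$. The operators $t_\sigma\otimes\sigma$ form a descent
datum. We denote the resulting exact functor by $\Wh$. It is the identity if $S=\emptyset$.

We use the following results of Lapid and Mao \cite[\S2]{LM}. Let $\pi$ be an irreducible
representation of $G(\Q_p)$ in characteristic $0$, and let $w\in\pi$, $w'\in\pi^\vee$. The integral
\begin{equation}\label{eq:LM}
\int\langle uw,w'\rangle\,\psi(u)^{-1}du,\qquad \mathrm{vol}\,U(\Z_p)=1,
\end{equation}
taken over a large enough compact open subgroup of $U(\Q_p)$, does not depend on that subgroup. It
defines a non-degenerate pairing between $\pi_{U,\psi}$ and $(\pi^\vee)_{U,\psi^{-1}}$. If $w$ and $w'$
are spherical and $s$ is the Satake parameter, its value is
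\begin{equation}\label{eq:LM2}
\frac{p^{\dim G}}{|G(\Fi_p)|}\,\det(1-p^{-1}\Ad(s)\mid\Lie\Gd)\,\langle w,w'\rangle.
\end{equation}

\begin{lemma}\label{lem:finite}
Let $H$ be an admissible $\Oo[G(\Q_S)]$-module without torsion, such that $H\otimes\overline E$ is
semisimple of finite length. Then $\Wh(H)$ is a free $\Oo$-module of finite rank.
\end{lemma}

\begin{proof}
It is torsion free by exactness, and it has finite rank by the uniqueness of Whittaker models. If
$w\in H$ and $w'$ is in the smooth $\Oo$-dual of $H$, the integral \eqref{eq:LM} lies in $\Oo'$.
Finitely many $w'$ therefore embed $\Wh(H)\otimes\Oo'$ in a finite free $\Oo'$-module.
\end{proof}

\subsection{The congruence relation}\label{ss:cong}

Let $q\notin S\cup\{\ell\}$. The space $Y$ is flat over $\Z_q$, the maps $p_1$ and $p_2$ are proper,
and the ordinary locus is dense in the special fibre. Let $C_j$ be the part of the fundamental cycle of
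this fibre on which the kernel of the isogeny generically has \'etale quotient of order $q^j$. The $C_j$
act on the cohomology of $X_{K,\overline\Fi_q}$, which is that of $X_{K,\overline\Q}$. We have $T_q=\sum C_j$
and $C_0=F_q$. We put
$$T'_q=\sum_{j=0}^g j\,C_j.$$

Let $\widehat T$ be the maximal torus of $\Gd$. The theorem of Chai and Faltings (\cite[VII.4]{CF}, see also \cite{Wed}) says that the action of $\He_q$
on the rational cohomology extends to an action of $E[\widehat T]^{\mathfrak S_g}$, the
Hecke algebra of the Siegel Levi subgroup. In this action $C_j$ is the sum of the $\nu_\epsilon$ such that $\epsilon$ has $j$
negative entries. In particular, on the eigenspace of $x$, the operator $F_q$ is killed by the
characteristic polynomial of $r(s_q(x))$.

Let $\beta$ be the endomorphism of $\Lie\Gd$ that is $g$ on the centre and $-1$ on
$\mathfrak{so}_{2g+1}$.

\begin{lemma}\label{lem:gradient}
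Let $s\in\widehat T(\overline E)$ be such that $r(s)$ has $2^g$ distinct eigenvalues. Consider a module
$r\otimes M$ over $\overline E[\widehat T]^{\mathfrak S_g}$ on which $\He_q$ acts through $s$ and $F_q$ acts by
$r(s)\otimes1$. Then $T'_q$ acts by $y\otimes1$, where $y\in\End(r)$ satisfies
$$\tr(\xi y)=2^{g-1}\tr(\beta(\xi)\,r(s))\qquad\text{for all }\xi\in\Lie\Gd.$$
\end{lemma}

\begin{proof}
The fibre at $s$ of $\overline E[\widehat T]^{\mathfrak S_g}$ over $\He_q$ consists of $2^g$ reduced points, which are
separated by $C_0$. The Weyl group acts on $\{\pm1\}^g$ by isometries of the Hamming distance. So, at the point where
$C_0=\nu_\epsilon(s)$, the value of $T'_q$ is
$$\sum_{\epsilon'}\ \sum_{a=1}^g\frac{1-\epsilon_a\epsilon'_a}{2}\,\nu_{\epsilon'}(s).$$
Let $h_a\in\mathfrak{so}_{2g+1}$ be the element that acts by $\epsilon_a$ on the line of weight $\nu_\epsilon$. Then
$$y=\frac g2\tr(r(s))-\frac12\sum_a\tr(h_a\,r(s))\,h_a.$$
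This gives the formula for $\xi=1$ and $\xi=h_a$. Both sides vanish on root vectors.
\end{proof}

\section{Galois representations and their deformations}

\subsection{The general theorem}\label{ss:hyp}

Let $\m$ be a maximal ideal of $\He$ with residue field $k$. We put
$$H=\varinjlim_{K_S}H^d(X_{K,\overline\Q},V)_\m,\qquad W=\Wh(H).$$
Let $\bar\rho:\Gamma\to\Gd(k)$ be continuous and unramified outside $S\cup\{\ell\}$, and put $\bar r=r\circ\bar\rho$.

A crystalline representation of $\Gamma_\ell$ with values in $\Gd$ is \emph{of weight $V$} if its Hodge--Tate cocharacter is
the one given by the infinitesimal character of $V$. This means that its standard representation has weights $0$ and
$\pm(\lambda_i+g+1-i)$, and that its similitude character has the weight imposed by the central character of $V$.
Let $R_\ell^\square$ be the ring of crystalline lifts of $\bar\rho|_{\Gamma_\ell}$ of weight $V$ \cite{Ba}. If
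it is not zero, it is flat over $\Oo$ of relative dimension $\dim\Gd+g^2$.

We consider the following hypotheses.

\begin{itemize}
\item[(H1)] $\ell\nmid 2g$, the representation $\bar r$ is absolutely irreducible, and complex conjugation has
eigenvalues of multiplicities $g$ and $g+1$ in the standard representation. If $S=\emptyset$, we also ask that
$\bar r\not\simeq\bar r(1)$.
\item[(H2)] $H^i(X_{K,\overline\Q},V/\varpi)_\m=0$ for $i\neq d$.
\item[(H3)] $H\otimes\overline E$ is a semisimple $\He[G(\Q_S)]$-module of finite length. For each system of eigenvalues
$x$ in it, there is a lift $\rho_x$ of $\bar\rho$, crystalline of weight $V$, such that the eigenspace of $x$ is a sum of copies of
$r\circ\rho_x$. For all $q\notin S\cup\{\ell\}$, the semisimple part of $\rho_x(F_q)$ is conjugate to $\pm s_q(x)$. For $q$ in a set
$\Pc$ of density one, the sign is $+$ and $r(s_q(x))$ has distinct eigenvalues.
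\item[(H4)] $R^\square_\ell$ is formally smooth over $\Oo$.
\end{itemize}

Let $(R,\rho_R)$ be the universal deformation of $\bar\rho$ that is unramified outside $S\cup\{\ell\}$
and whose restriction to $\Gamma_\ell$ comes from $R_\ell^\square$. Let $\T$ be the subalgebra of
$\End_\Oo(W)$ generated by the $\He_q$, $q\in\Pc$.

\begin{theorem}\label{th:main}
Suppose that \textup{(H1)--(H4)} hold and that $W\neq0$. Then $R\simeq\T$, this ring is a complete intersection, and
$W\simeq(r\circ\rho_R)^{\oplus m}$ for some $m\geq1$.
\end{theorem}

This theorem is proved in \ref{ss:proof}. By (H2), the module $H$ is torsion free and
$H/\varpi^n=\varinjlim H^d(X_{K,\overline\Q},V/\varpi^n)_\m$. By (H3) and Lemma \ref{lem:finite}, $W$ is finite free over $\Oo$ and $\T$ is reduced.

\begin{lemma}\label{lem:typic}
Under the hypotheses of the theorem, $R$ is topologically generated by the $t_q=\tr r(\rho_R(F_q))$, $q\in\Pc$. There
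is a surjection $R\to\T$ sending $t_q$ to $T_q$, and $W\simeq r_\T\otimes_\T N$, where
$r_\T=(r\circ\rho_R)\otimes_R\T$ and $N$ is a faithful $\T$-module with trivial action of $\Gamma$.
\end{lemma}

\begin{proof}
A tangent vector of $R/\varpi$ is a class in $H^1(\Gamma,\Lie\Gd_k)$. Suppose that it kills the $t_q$. Then it gives a
deformation of $\bar r$ with constant trace. This deformation is trivial because $\bar r$ is absolutely irreducible. As $\Lie\Gd$
is a direct summand of $\End(r)$, the class is zero. This proves the first assertion.

The $\rho_x$ that occur in $W$ define a map from $R$ to $\T\otimes\overline E$, whose image is $\T$ by the first assertion.
The map $\T[\Gamma]\to\End_\T(r_\T)$ is onto by Burnside's theorem and Nakayama's lemma. Its kernel kills $W\otimes\overline E$, hence
$W$. We conclude by Morita equivalence.
\end{proof}

\subsection{Verification of the hypotheses}

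\begin{proposition}\label{prop:hyp}
Let $\m$ be the maximal ideal of a cuspidal representation $\pi$ that contributes to the cohomology with coefficients in $V$, is unramified outside
$S$ and is generic at $S$. In each of the following cases, $W\neq0$ and there is a $\bar\rho$ such that \textup{(H1)--(H4)} hold.
\begin{itemize}
\item[(a)] $g=1$, $\lambda_1\leq\ell-3$, the Galois representation of $\pi$ is irreducible modulo $\ell$, and $S\neq\emptyset$ if $\ell=3$.
\item[(b)] The hypotheses of Theorem \ref{th:1} hold.
\end{itemize}
\end{proposition}

\begin{proof}
In both cases, the roots take values less than $\ell-1$ on the Hodge--Tate cocharacter, and the derived group of $\Gd$ is
simply connected. So $R^\square_\ell$ is formally smooth as soon as it is non-zero \cite[Theorem A]{BL}, and (H4) follows from (H3).
Once (H2) is known, $\pi$ occurs in $H$, so $W\neq0$. In case (a), the properties (H1)--(H3) are
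classical. We treat case (b). Let $\bar\sigma$ be the standard Galois representation of $\pi$ modulo $\ell$.

\emph{The boundary.} A system of eigenvalues in the mod $\ell$ cohomology of the Borel--Serre boundary comes, by the
Satake map, from the mod $\ell$ cohomology of a Levi subgroup $\GL_a\times\GSp_{2g-2a}$ with $a\geq1$ (see \cite[\S3]{NT}). Scholze
attaches Galois representations to the torsion classes of $\GL_a$ and $\Sp_{2g-2a}$ \cite[\S\S4.3, 5.1--5.4]{Sc}. So the standard Hecke polynomials of such a system
are the characteristic polynomials of a sum of representations of dimensions $a$, $2g-2a+1$ and $a$. As $\bar\sigma$ is irreducible, the cohomology of the boundary vanishes at $\m$.

\emph{Proof of \textup{(H2)}.} The abelianization of the image of $\bar\sigma$ has order at most $2$. So there is an odd prime
$q\notin S\cup\{\ell\}$ with $\bar\sigma(F_q)=1$ and $q\not\equiv1\bmod\ell$. No root takes the value $q$ on $s_q(\m)$, and $\ell$ is larger than the Coxeter
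number $2g$. Under these conditions, Yang and Zhu \cite{YZ} prove that the cohomology with coefficients in $\overline\Fi_\ell$, localized at $\m$, vanishes
in degrees $<d$, at any neat level that is hyperspecial at $q$. The Hochschild--Serre spectral sequence gives the same for $V/\varpi$. This also applies to the duals of $V$ and $\m$. Poincar\'e
duality and the previous step now give (H2).

\emph{Finiteness.} By the first step, $H\otimes\overline E$ consists of interior cohomology. So it is semisimple and comes from the discrete spectrum. Let $x$ be one of its
systems of eigenvalues. By \cite{A} and \cite[Theorem 2.1.1]{BLGGT}, it has a transfer $\Pi_x$ to $\GL_{2g+1}$, and a Galois representation
$\sigma_x$ with values in $\SO_{2g+1}$. This lifts $\bar\sigma$, so $\Pi_x$ is cuspidal. The Swan conductors of $\sigma_x$ at $S$ are those
of $\bar\sigma$. So the conductor of $\Pi_x$ is bounded, and there are finitely many $\Pi_x$. The same holds for the central characters. The local packets of $\Sp_{2g}$ are
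finite, so only finitely many representations of $G(\Q_S)$ occur, and $H\otimes\overline E$ has finite length.

\emph{Construction of $\rho_x$.} We use an argument in the style of \cite{FN}. The image of $\sigma_x$ is infinite, because its Hodge--Tate weights are not all zero. It acts irreducibly on
$\mathfrak{so}_{2g+1}$, because this is true modulo $\ell$. So it is Zariski dense in $\SO_{2g+1}$. Let $H_x$ be the eigenspace of $x$ at a small finite level. By means of $\sigma_x$ and of
the central character, $\Gamma$ maps to $\SO_{2g+1}\times\Gm\times\GL(H_x)$. Let $\mathcal G$ be the Zariski closure of its image, and let $\widetilde{\mathcal G}$ be the
inverse image of $\mathcal G$ in $\Gd\times\GL(H_x)$. Write $P_a$ for the characteristic polynomial of $r(a)$. By \ref{ss:cong} and Chebotarev's theorem, every $(a,u)\in\widetilde{\mathcal G}$ satisfies
$$P_a(u)=0\quad\text{or}\quad P_a(-u)=0.$$
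The second equation fails at the identity, so the first one holds on $\widetilde{\mathcal G}^\circ$.

It follows that the kernel of $\widetilde{\mathcal G}^\circ\to\Gd$ is unipotent. The image contains $\Spin_{2g+1}$, so this kernel is the unipotent radical. It also
follows that the general element of $\widetilde{\mathcal G}^\circ$ is semisimple, and that the weights of a Levi subgroup on $H_x$ are weights of $r$. As $r$ is minuscule, $H_x$ is a
multiple of $r$ for this Levi subgroup. Every non-zero subrepresentation of $\End(H_x)$ then has a non-zero vector of weight $0$. If the unipotent radical were not trivial, the Cartan subgroups
would therefore not be tori, and the general element would not be semisimple. So it is trivial.

Thus $H_x=r\otimes M$, where $M$ is a representation of $\pi_0(\widetilde{\mathcal G})$. Every component contains an element $(a,u)$ with $a$ central. The equations above then show that
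$\widetilde{\mathcal G}$ acts on $M$ by a character with values in $\{\pm1\}$. This character is non-trivial on $(-1,1)$, so its kernel is isomorphic to $\mathcal G$. We obtain
$\rho_x:\Gamma\to\Gd(\overline E)$, lifting $\sigma_x$, such that $H_x$ is a multiple of $r\circ\rho_x$. It is crystalline because $H_x$ is, and its weight can be read on $\SO_{2g+1}\times\Gm$.

By construction, the semisimple part of $\rho_x(F_q)$ is conjugate to $\pm s_q(x)$. Let $\Pc$ be the set of the $q$ such that, for all $x$, the matrix $r(\rho_x(F_q))$ has distinct eigenvalues and non-zero trace.
It has density one. For $q\in\Pc$, the congruence relation forces the sign to be $+$.

\emph{End of the proof.} We conjugate the $\rho_x$ so that the $\sigma_x$ are integral and reduce to $\bar\sigma$. The $\rho_x$ are then integral, and their reductions differ by quadratic characters. Let
$\bar\rho$ be one of these reductions. The representation $\bar r$ is absolutely irreducible on the commutator subgroup of $\Gamma$, so it is not isomorphic to any of its non-trivial twists. All the reductions have the
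same traces at $\Pc$, so they are equal. This gives (H3). It also gives (H1), the assertion on complex conjugation being \cite{T2}.
\end{proof}

\subsection{A free module of cohomology classes}\label{ss:P}

From now on we assume the hypotheses of Theorem \ref{th:main}. Choose $q_1,\dots,q_e\in\Pc$ such that the $dt_{q_i}$ form a basis of the cotangent space of
$R/\varpi$, and choose $a_i\in\Oo$ congruent to $t_{q_i}$. Put
$$A=\Oo[[x_1,\dots,x_e]]\twoheadrightarrow R\twoheadrightarrow\T,\qquad x_i\mapsto t_{q_i}-a_i.$$
Let $I\subset J$ be the kernels of $A\to R$ and $A\to\T$. For $f\in A$, we write $df\in\T^e$ for the image of $(\partial f/\partial x_i)_i$.

Let $\g=\Lie\Gd\otimes\T$, with the adjoint action of $\Gamma$, and let $\g^*$ be its $\T$-dual. Define $\tau_i\in\g^*$ by
$$\tau_i(\xi)=\tr(\xi\,r_\T(F_{q_i})).$$
A derivation $D$ from $R$ to a finite $\T$-module $M$ corresponds to a class $c_D\in H^1(\Gamma,\g\otimes M)$, and $D(t_{q_i})=\tau_i(c_D(F_{q_i}))$.
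By the choice of $q_i$, the form $\tau_i$ is not zero modulo the maximal ideal.

By (H4), the derivations from $R_\ell^\square$ to $M$ form a module $Z\otimes_\T M$ of cocycles of $\Gamma_\ell$ with values in $\g\otimes M$, where $Z$ is free of rank
$\dim\Gd+g^2$. It contains the coboundaries.

Let $\Ht^*$ denote the cohomology of the fibre of $R\Gamma(\Gamma,-)\to\prod_{p\in S}R\Gamma(\Gamma_p,-)$. We have
\begin{equation}\label{eq:H0}
\Ht^0(\End_\T(r_\T)(1)\otimes M)=\Ht^0(\g^*(1)\otimes M)=0
\end{equation}
for every finite $\T$-module $M$. This is obvious if $S\neq\emptyset$, and it follows from (H1) otherwise. For $v\notin S\cup\{\ell\}$, the \emph{residue} at $v$ of a class with coefficients in
$\g^*(1)\otimes M$ is its image in $H^1(I_v,\g^*(1)\otimes M)=\g^*\otimes M$.

\begin{definition}
Let $M$ be a finite $\T$-module, with Pontryagin dual $M^\vee$. We define $P(M)\subset\Ht^1(\g^*(1)\otimes M)$ by the following conditions:
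\begin{itemize}
\item[$\bullet$] at $\ell$, the class is orthogonal to $Z\otimes M^\vee$ for local duality;
\item[$\bullet$] at $q_i$, its residue has the form $\tau_i\otimes m_i$;
\item[$\bullet$] at the other primes outside $S$, its residue is zero.
\end{itemize}
We write $\res:P(M)\to M^e$ for the map given by the $m_i$. If $M$ is finitely generated, we put $P(M)=\varprojlim P(M/\varpi^n)$. We put $P=P(\T)$.
\end{definition}

\begin{proposition}\label{prop:P}
\begin{itemize}
\item[(i)] The $\T$-module $P$ is free of rank $e$, and $P(M)=P\otimes_\T M$.
\item[(ii)] For every $\theta\in P$, there is an $f\in I$ such that $\res\theta=df$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $M$ be finite. Consider the Selmer group $\mathrm{Sel}$ of $\g\otimes M^\vee$ with the following local conditions $\mathcal L_v$. There is no condition at $S$. At $\ell$ we take the image of
$Z\otimes M^\vee$. At $q_i$ we take the unramified classes $c$ with $\tau_i(c(F_{q_i}))=0$. Elsewhere we take the unramified classes. Then $\mathrm{Sel}$ is the group of the derivations $R\to M^\vee$ that kill the
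$t_{q_i}$, so it is zero.

Put $M'=\g^*(1)\otimes M$, and let $\mathrm{Sel}^\perp\subset H^1(\Gamma,M')$ be the dual Selmer group. There is an exact sequence
$$0\to H^0(\Gamma,M')\to\prod_{p\in S}H^0(\Gamma_p,M')\to P(M)\to\mathrm{Sel}^\perp\to0.$$
The Greenberg--Wiles formula \cite[\S2.3]{DDT} reads
$$\frac{|\mathrm{Sel}|}{|\mathrm{Sel}^\perp|}=\frac{|H^0(\Gamma,\g\otimes M^\vee)|}{|H^0(\Gamma,M')|}\prod_v\frac{|\mathcal L_v|}{|H^0(\Gamma_v,\g\otimes M^\vee)|}.$$
Here $|H^0(\Gamma,\g\otimes M^\vee)|=|M|$, by Schur's lemma. The local factor is $|H^0(\Gamma_p,M')|$ for $p\in S$. It is $|M|^{g^2}$ at $\ell$, $|M|^{-1}$ at $q_i$, $|M|^{-g^2-1}$ at $\infty$ by (H1), and $1$ elsewhere. Therefore
$$|P(M)|=|M|^e.$$

The functor $M\mapsto\Ht^1(\g^*(1)\otimes M)$ is left exact by \eqref{eq:H0}. The functor $M\mapsto P(M)$ is the kernel of a map from it to a product of exact functors, namely $Z^*\otimes M$, the
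$(\g^*/\tau_i)\otimes M$, and copies of $\g^*\otimes M$. So it is left exact, and it is exact by the formula for its order. Hence $P(M)=P(\T/\varpi^n)\otimes M$ if $\varpi^nM=0$, and $P(\T/\varpi^n)$ is flat over $\T/\varpi^n$, so free of rank $e$. We
conclude by passing to the limit.

(ii) Let $\res\theta=(m_i)$, and let $D$ be a derivation from $R$ to $(\T/\varpi^n)^\vee$. The sum of the local pairings of $\theta$ with $c_D$ is zero. These pairings vanish at $S$, where $\theta$ is trivial, and at all the other places except the
$q_i$. At $q_i$, the pairing is $\langle m_i,D(t_{q_i})\rangle$, up to a sign that does not depend on $i$. So $\sum m_i\,dt_{q_i}=0$ in $\Omega_{R/\Oo}\otimes_R\T=\T^e/dI$.
\end{proof}

\section{A criterion for freeness}

Let $A$ be a noetherian local ring with residue field $k$, let $N$ be a finitely generated $A$-module, and let $f\in A$ kill $N$. If $0\to N\to N'\to N\to0$ is an extension, then multiplication by
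$f$ on $N'$ induces a map from the quotient $N$ to the submodule $N$. This defines an $A$-linear map
$$\ev_f:\Ext^1_A(N,N)\to\End_A(N).$$
It is linear in $f$, and it is zero if $f$ is in the square of the annihilator of $N$.

The next proposition is a version for modules of the theorem of Vasconcelos on free summands of conormal modules \cite{V}. It is also close to the theory of liftings of \cite{ADS}.

\subsection{Statement and proof}

\begin{proposition}\label{prop:free}
Suppose that $N$ has projective dimension at most $e$. Let $f_1,\dots,f_e\in A$ kill $N$, and suppose that there are $\gamma_1,\dots,\gamma_e\in\Ext^1_A(N,N)$ with
$\ev_{f_j}(\gamma_i)=\delta_{ij}\,\mathrm{id}_N$. Then $N$ is free over $A/(f_1,\dots,f_e)$.
\end{proposition}

\begin{proof}
Let $(F_\bullet,\partial)$ be a minimal free resolution of $N$. Choose maps $s_j:F_\bullet\to F_{\bullet+1}$ with $\partial s_j+s_j\partial=f_j$. Represent $\gamma_i$ by a map
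$F_\bullet\to F_{\bullet-1}$ that anticommutes with $\partial$. Then $\gamma_is_j+s_j\gamma_i$ commutes with $\partial$ and induces $\ev_{f_j}(\gamma_i)$ on $N$, so it is homotopic to $\delta_{ij}$.
As the resolution is minimal, we have on $F_\bullet\otimes k$
$$\gamma_is_j+s_j\gamma_i=\delta_{ij}.$$
In the product $\gamma_e\cdots\gamma_1s_1\cdots s_e$, replace $\gamma_1s_1$ by $1-s_1\gamma_1$, and move $s_1$ to the left past $\gamma_2,\dots,\gamma_e$. Repeating this, we find operators $b_j$ of degree $-1$ such that
$$\gamma_e\cdots\gamma_1s_1\cdots s_e=1+\sum_js_jb_j.$$
The left side is zero on $F_1\otimes k$, because $F_{e+1}=0$. By Nakayama's lemma, $F_1=\sum s_jF_0$. Hence $\partial F_1=\sum f_jF_0$, and $N=F_0/(f_1,\dots,f_e)F_0$.
\end{proof}

\section{Flach classes on Siegel varieties}

\subsection{The Hodge torsor}\label{ss:torsor}

Let $\pi_L:\widetilde L\to\widetilde X$ be the torsor of the generators of $\det\omega_{\mathsf A^\vee}$. This line bundle is functorial for quasi-isogenies in characteristic $0$, so the action of $G(\Af)$ lifts to
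$\widetilde L$. We write $L_K=[\widetilde L/K]$. Put $\Lambda=\Oo/\varpi^n$ and $\Kc=R\pi_{L*}\Lambda$. There is an equivariant triangle
\begin{equation}\label{eq:Gysin}
\Lambda\to\Kc\to\Lambda(-1)[-1]\to\Lambda[1].
\end{equation}

The cohomology of $\widetilde X_{\overline\Q}$ with coefficients in $\Kc$ is a complex of smooth representations of $G(\Af)\times\Gamma$. We tensor it with $V$, take derived $K^S$-invariants, apply $\Wh$ and localize at $\m$. We get a complex
$D_n$ of $\He\otimes\Lambda$-modules with a smooth action of $\Gamma$. It is essential that $\He$ acts on the complex itself, as in \cite[\S2]{NT}. By (H2), the only cohomology groups of $D_n$ are
$$H^d(D_n)=W_n,\qquad H^{d+1}(D_n)=W_n(-1),\qquad\text{where }W_n=W/\varpi^n.$$
Let $A_n=\Lambda[x_1,\dots,x_e]$ act through $x_i\mapsto T_{q_i}-a_i$. The complex $D_n$ defines a class
$$c_n\in\Ext^2_{A_n[\Gamma]}(W_n(-1),W_n),$$
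and these classes are compatible as $n$ varies.

Let $f\in J$ be a polynomial. The cohomology in degree $d+1$ of the fibre of $f:D_n\to D_n$ is an extension of $W_n(-1)$ by $W_n$. In the limit, we get an extension of Galois modules
$$0\to W\to\Ec_f\to W(-1)\to0.$$
The endomorphism $f$ of $D_n$ is, up to sign, the composite
\begin{equation}\label{eq:factor}
D_n\to W_n(-1)[-d-1]\xrightarrow{[\Ec_f]}W_n[-d]\to D_n.
\end{equation}

\subsection{Restriction to the primes of good reduction}

\begin{proposition}\label{prop:residue}
Let $v\notin S\cup\{\ell\}$. The image of $[\Ec_f]$ in $H^1(I_v,\End(W)(1))=\End(W)$ is zero if $v$ is not one of the $q_i$. If $v=q_i$, it is
$\pm(\partial f/\partial x_i)\,T'_{q_i}$, with a sign that depends neither on $i$ nor on $f$.
\end{proposition}

\begin{proof}
Let $X$ be the smooth model of $X_K$ over the strict henselization of $\Z_v$, with generic fibre $X_\eta$ and special fibre $X_s$. The torsor $L_K$ extends to $X$, so $\F=\Kc\otimes V$ extends to a complex with locally
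constant cohomology. Because of the toroidal compactifications, it has the same cohomology on $X$, on $X_s$ and on $X_{\overline\eta}$. Let $\varepsilon\in H^1(\eta,\Lambda(1))$ be the Kummer class of $v$. The Gysin sequence gives
$$H^i(X_\eta,\F)=H^i(X,\F)\oplus\varepsilon\,H^{i-1}(X,\F)(-1),$$
and the second projection is the residue along $X_s$. A Hecke operator $t$ acts on the left side and commutes with $\varepsilon$. So it has the form $t^0+\varepsilon\,\delta(t)$, where $t^0$ is its action on the geometric cohomology and $\delta$
satisfies the Leibniz rule.

Let $\iota$ be the composite $\Kc\to\Lambda(-1)[-1]\to\Kc(-1)[-1]$. We claim that $\delta(T_q)=0$ if $q\neq v$, and that, up to a universal sign, $\delta(T_v)$ is the composite
\begin{equation}\label{eq:delta}
H^i(X_s,\F)\to H^{i-1}(X_s,V/\varpi^n)(-1)\xrightarrow{T'_v}H^{i-1}(X_s,V/\varpi^n)(-1)\to H^{i-1}(X_s,\F)(-1),
\end{equation}
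where the outer maps come from the two factors of $\iota$.

If $q\neq v$, the correspondence $T_q$ and its lift to $L_K$ extend to finite \'etale correspondences over $X$. So $T_q$ preserves $H^i(X,\F)$, which is the first claim.

Let $q=v$. The operator $T_v$ is defined by a cohomological correspondence $u:p_2^*\F\to p_1^!\F$ on $Y_\eta$. Let $j$ and $i$ be the inclusions of $Y_\eta$ and $Y_s$ in $Y$. By purity on $X$, we have
$i^!p_1^!\F=p_{1,s}^!\F(-1)[-2]$. So the composite
$$p_2^*\F\xrightarrow{u}Rj_*j^*p_1^!\F\to i_*i^!p_1^!\F[1]$$
is a correspondence $\partial u:p_{2,s}^*\F\to p_{1,s}^!\F(-1)[-1]$ on $Y_s$. As $p_1$ is proper, $\delta(T_v)$ is the map induced by $\partial u$.

The source of $\partial u$ is in degrees $\leq1$. Its target is in degrees $\geq1$, because $X_s$ is smooth and $\dim Y_s=\dim X_s$. So $\partial u$ is the same thing as a map of sheaves
$$p_{2,s}^*(V/\varpi^n)\to\mathcal H^0(p_{1,s}^!(V/\varpi^n)).$$
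The sheaf on the right has no section supported in dimension $<d$. It is therefore enough to compute $\partial u$ near the generic points of $Y_s$.

Near a generic point of $C_j$, the map $p_1$ is quasi-finite and flat, so the trace map $p_1^*\to p_1^!$ is defined integrally. The kernel of the dual isogeny has multiplicative part of order $v^j$. So the map
$\det\omega_{\mathsf A^\vee}\to\det\omega_{\mathsf A'^\vee}$ is $v^j$ times an integral isomorphism. Now the action $\Gm\times L_K\to L_K$ induces the map $(1,\iota):\Kc\to\Kc\oplus\Kc(-1)[-1]$. So the point $v^j$ of $\Gm$ acts on $\Kc$ by
$1+j\varepsilon\iota$. Thus $u$ is the composite of $1+j\varepsilon\iota$ with a correspondence that extends over $Y_s$, and $\partial u$ is $j$ times the fundamental class. This proves \eqref{eq:delta}.

We now pass to the limit over $K_S$, apply $\Wh$ and localize. The group $H^{d+1}(X_\eta,\F)$ becomes $H^{d+1}(I_v,D_n)$, and $f^0$ becomes zero. By \eqref{eq:factor}, $\delta(f)$ is then, up to sign, the restriction of $[\Ec_f]$ to $I_v$. The operator $T'_v$ commutes with
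$\T$, so the Leibniz rule gives the result.
\end{proof}

\begin{proposition}\label{prop:cris}
The representation $\Ec_f\otimes E$ is crystalline at $\ell$.
\end{proposition}

\begin{proof}
Call a \emph{good pair} a smooth proper $\Z_\ell$-scheme together with the complement of a relative divisor with normal crossings. For a good pair, the crystalline comparison isomorphism is induced by a Galois equivariant map of complexes, functorial in the pair
\cite[\S3]{Be}. So the cone of a linear combination of pullbacks along morphisms of good pairs has crystalline cohomology.

The representation $\Ec_f\otimes E$ is a subquotient of a sum of copies of the cohomology of the cone of $f$ on $R\Gamma(L_{K,\overline\Q},V_E)$, for some $K$. We may shrink $K$ away from $\ell$ and the $q_i$, and so assume it neat. Choose a smaller level $K'$, still maximal at $\ell$, such
that the composite of $f$ with the pullback to $L_{K'}$ is a linear combination $\sum b_a\,g_a^*$ of pullbacks by elements $g_a\in G(\Af^\ell)$. The pullback to $L_{K'}$ is split injective with rational coefficients. So it is enough to treat the cone of $\sum b_a\,g_a^*$.

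Up to a Tate twist, $V_E$ is a direct summand of the relative $H^i$ of a power $\mathsf A^m$ of the universal abelian scheme. The $g_a$ act on it, up to scalars, through isogenies of degree prime to $\ell$. This $H^i$ is the summand of the total direct image on which multiplication by
$2$ acts by $2^i$, and multiplication by $2$ commutes with the isogenies. So we are reduced to a linear combination of pullbacks between the schemes $\mathsf A^m\times_XL$ of levels $K$ and $K'$, with constant coefficients.

These schemes are the open parts of good pairs, obtained by taking $\mathbb P^1$-bundles over the toroidal compactifications of $\mathsf A^m$. The finitely many maps extend if the cone decompositions at level $K'$ are fine enough (\cite[VI.1]{CF}, \cite{La}).
\end{proof}

\subsection{Restriction to the primes of $S$}

Let $p\in S$, and let $C$ be the completion of $\overline\Q_p$. In this section $\Lambda=\Oo'/\varpi^n$. Let $\Fl$ be the Lagrangian Grassmannian over $\Q_p$, seen as a diamond. It parametrizes minuscule modifications of the trivial $G$-bundle on the
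Fargues--Fontaine curve, at the point $\infty$ given by the untilt. This gives a map $\mathrm{BL}:[\Fl/G(\Q_p)]\to\Bun_G$ \cite{FS}. We use cohomology with compact support on stacks as in \cite{GHW}.

The next lemma is the analogue on the Fargues--Fontaine curve of the minuscule case of the geometric Casselman--Shalika formula (cf.\ \cite{NP}).

\begin{lemma}\label{lem:CS}
Let $\Fl_w\subset\Fl_C$ be a $B$-orbit that is not open, and let $\mathcal G\in D(\Bun_G,\Lambda)$. Then
$R\Gamma_c(\Fl_w,\mathrm{BL}^*\mathcal G)_{U(\Q_p),\psi}=0$.
\end{lemma}

\begin{proof}
The $B$-structure of the trivial bundle induces a $B$-structure on its modifications. Over $\Fl_w$, the associated $T$-bundle is a constant bundle $\mathcal T$. It is the modification of the trivial bundle by the cocharacter that defines the $T$-fixed point of $\Fl_w$.
For a root $\alpha$, the line bundle $\alpha(\mathcal T)$ is $\Oo(-1)$, $\Oo$ or $\Oo(1)$, where $\Oo$ now denotes the structure sheaf of the curve. It is $\Oo(-1)$ exactly when the root group of $\alpha$ moves that fixed point.
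Let $\Delta$ be the set of the simple roots such that $\alpha(\mathcal T)=\Oo(1)$. It is not empty, for otherwise no negative root group would move the fixed point, and $\Fl_w$ would be open.

Let $\mathcal B$ be the stack of $B$-bundles whose $T$-bundle is identified with $\mathcal T$. The map $\mathrm{BL}$ factors through
$$h:[\Fl_w/U(\Q_p)]\to\mathcal B.$$
Let $\mathcal L$ be the local system of rank one on the source defined by $\psi^{-1}$. The complex in the statement is the compactly supported cohomology of $\mathrm{BL}^*\mathcal G\otimes\mathcal L$. By the projection formula, it is enough to prove that $h_!\mathcal L=0$.

The stack of $U$-bundles is the classifying stack of $U(\Q_p)$. So the fibre $\Phi$ of $h$ at a geometric point $\Ec$ is the space of the minuscule modifications $\Ec'$ of $\Ec$ that turn $\mathcal T$ back into the trivial bundle. This is a Bruhat cell. It is an affine space, with one
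coordinate for each positive root such that $\alpha(\mathcal T)=\Oo(1)$.

For a simple root $\alpha$, the bundles $\Ec$ and $\Ec'$ give extensions $\Ec_\alpha$ of $\Oo$ by $\alpha(\mathcal T)$, and $\Ec'_\alpha$ of $\Oo$ by $\Oo$. The splittings of $\Ec'_\alpha$ form a $\Q_p$-torsor over $\Phi$. The restriction of
$\mathcal L$ to $\Phi$ is the tensor product of the local systems defined by these torsors and by non-trivial characters $\psi_\alpha$ of $\Q_p$.

If $\alpha\notin\Delta$, then $\Ec'_\alpha$ is the pushout of $\Ec_\alpha$ along $\alpha(\mathcal T)\to\Oo$, and the torsor is constant. If $\alpha\in\Delta$, then $\Ec'_\alpha$ is the subsheaf of $\Ec_\alpha$ given by a splitting of the fibre of $\Ec_\alpha$ at $\infty$.
These splittings form an affine line, and the map from $\Phi$ to this line is the coordinate of index $\alpha$. The torsor is the pullback of the map from the global splittings of $\Ec_\alpha$ to its splittings at $\infty$. This map is isomorphic to the quotient map
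$$\mathcal{BC}(\Oo(1))\to\mathcal{BC}(\Oo(1))/\Q_p=\mathbb A^1.$$
The Banach--Colmez space $\mathcal{BC}(\Oo(1))$ is a perfectoid open disc. Its compactly supported cohomology is $\Lambda(-1)[-2]$, and translations act trivially on it. So its $\psi_\alpha$-coinvariants vanish. That is, the local system of $\psi_\alpha$ on $\mathbb A^1$ has no compactly supported
cohomology. As $\Delta\neq\emptyset$, the K\"unneth formula gives $R\Gamma_c(\Phi,\mathcal L)=0$.
\end{proof}

\begin{proposition}\label{prop:trivial}
The restriction of $c_n$ to $\Ext^2_{A_n[\Gamma_p]}(W_n(-1),W_n)$ is zero.
\end{proposition}

\begin{proof}
It is enough to prove this after extension of scalars to $\Oo'$. Let $\mathcal X$ be the locus of good reduction in the diamond of $\widetilde X_{\Q_p}$, and let $\pi_{\mathrm{HT}}:\mathcal X\to\Fl$ be the Hodge--Tate period map. We use two known results.
First, restriction from $\widetilde X_{\overline\Q_p}$ to $\mathcal X_C$ is an isomorphism on cohomology with coefficients in $\Lambda$ \cite{LS}. Second, at each level prime to $p$, the map $\pi_{\mathrm{HT}}$ is quasicompact, quasiseparated, and equivariantly the base change by
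$\mathrm{BL}$ of a map from the Igusa stack to $\Bun_G$ (\cite{Z}, \cite{DHKZ}). So $R\pi_{\mathrm{HT}*}\Lambda$ comes from $\Bun_G$.

Let $j:\mathcal U\to\mathcal X$ be the inverse image of the open $B$-orbit. By Lemma \ref{lem:CS} and excision, the map
$$R\Gamma(\mathcal X_C,j_!j^*\F)\to R\Gamma(\mathcal X_C,\F)$$
is an isomorphism on $(U(\Q_p),\psi)$-coinvariants for $\F=\Lambda$. By \eqref{eq:Gysin}, it is also one for $\F=\Kc$. So the complex $D_n$, with its actions of $\He$ and $\Gamma_p$, can be computed from $R\Gamma(\mathcal X_C,j_!j^*\Kc)$.

Let $e_1,\dots,e_g$ be the standard basis of the $B$-stable Lagrangian subspace of $\Q_p^{2g}$. The open set $\mathcal U$ is the locus where the Hodge--Tate map
$\Q_p^{2g}\simeq V_p\mathsf A\to\omega_{\mathsf A^\vee}$ sends these vectors to a basis. So the image of $e_1\wedge\dots\wedge e_g$ is a section of $\widetilde L$ over $\mathcal U$. It is defined over $\Q_p$, and it is invariant under
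$U(\Q_p)\times G(\Af^p)$. It therefore splits the triangle \eqref{eq:Gysin} over $\mathcal U_C$, equivariantly for $\Gamma_p\times U(\Q_p)\times G(\Af^p)$. Hence $D_n$ is the sum of its shifted cohomology groups in the derived category of $A_n[\Gamma_p]$-modules.
\end{proof}

\section{Freeness of the cohomology}

\subsection{Proof of the main theorem}\label{ss:proof}

Recall that $W=r_\T\otimes_\T N$. We put $\mathsf E^j=\Ext^j_A(N,N)$. These are finitely generated $\T$-modules, and $\mathsf E^0=\End_\T(N)$ is torsion free.

\begin{proposition}\label{prop:gamma}
There is a class $\gamma\in\Ht^1(\g^*(1)\otimes\mathsf E^1)$ such that, for every $f\in J$, the class $\kappa(f)=\ev_f(\gamma)$ lies in $P(\mathsf E^0)$ and satisfies
$$\res\kappa(f)=df\otimes\mathrm{id}_N.$$
\end{proposition}

\begin{proof}
Let $\mathcal I^\bullet$ be an injective resolution of $W_n$ in the category of smooth $A_n[\Gamma]$-modules, and put $\mathcal C_n=\Hom_{A_n}(W_n(-1),\mathcal I^\bullet)$. As $W$ is flat over $\Oo$, the cohomology of this complex is
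$$H^j(\mathcal C_n)=\End_\T(r_\T)(1)\otimes_\T\Ext^j_A(N,N/\varpi^n).$$
The class $c_n$ lies in $H^2(\Gamma,\mathcal C_n)$. By Proposition \ref{prop:trivial}, it lifts to $\Ht^2(\mathcal C_n)$. The set of its lifts is finite, because the groups $H^1(\Gamma_p,\mathcal C_n)$ are finite. So we can choose lifts that are compatible as $n$ varies.

In the spectral sequence $\Ht^a(H^b(\mathcal C_n))\Rightarrow\Ht^{a+b}(\mathcal C_n)$, the terms with $a=0$ vanish by \eqref{eq:H0}. So there is an edge map $\Ht^2(\mathcal C_n)\to\Ht^1(H^1(\mathcal C_n))$. We apply it to our lifts and pass to the limit. We obtain
$$\gamma_0\in\Ht^1(\End_\T(r_\T)(1)\otimes\mathsf E^1).$$

The map $\ev_f$ depends only on $f$ modulo $J^2$, so we may assume that $f$ is a polynomial. Multiplication by $f$ on $\mathcal I^\bullet$ is homotopic to zero. Composition with a homotopy is a $\Gamma$-equivariant map of complexes $\mathcal C_n\to\mathcal C_n[-1]$. Up to sign, it induces
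$\ev_f$ on $H^1(\mathcal C_n)$, and it sends $c_n$ to the class of $\Ec_f$ modulo $\varpi^n$. So the image of $\ev_f(\gamma_0)$ in $H^1(\Gamma,\End_\T(W)(1))$ is $\pm[\Ec_f]$.

As $\ell\nmid2g$, the endomorphism $\beta$ of \ref{ss:cong} is invertible. Let $\gamma$ be the image of $\gamma_0$ by the equivariant map
$$\End_\T(r_\T)\to\g^*,\qquad y\mapsto\bigl(\xi\mapsto\pm2^{1-g}\tr(\beta^{-1}(\xi)\,y)\bigr).$$
By Proposition \ref{prop:residue} and Lemma \ref{lem:gradient}, we can choose the sign so that the residue of $\kappa(f)$ at $q_i$ is $\tau_i\otimes(\partial f/\partial x_i)\,\mathrm{id}_N$ for all $i$ and $f$. This equality can be checked after
tensoring with $\overline E$, since $\mathsf E^0$ is torsion free. The residues at the other primes outside $S\cup\{\ell\}$ vanish.

It remains to check the condition at $\ell$. Put $M=\Hom_\Oo(\mathsf E^0,E)$. Then $Z\otimes M$ maps onto $Z\otimes(\mathsf E^0)^\vee$. The classes of the cocycles in $Z\otimes M$ lie in the Bloch--Kato subspace $H^1_f$, because they correspond to crystalline deformations. The class
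$\kappa(f)$ lies in $H^1_f$ by Proposition \ref{prop:cris}. These two subspaces are orthogonal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The algebra $\T_E$ is \'etale over $E$, so the $df$, $f\in J$, span $\T_E^e$. Moreover $\T_E\cdot\mathrm{id}_N$ is a direct summand of $\mathsf E^0\otimes E$. So Proposition \ref{prop:gamma} shows that
$\res:P\otimes E\to\T_E^e$ is onto. Both modules are free of rank $e$ over $\T_E$, so this map is bijective. Hence $\res$ is injective on the torsion free module $P(\mathsf E^0)=P\otimes\mathsf E^0$.

Let $\theta_1,\dots,\theta_e$ be a basis of $P$. By Proposition \ref{prop:P} (ii), there are $f_1,\dots,f_e\in I$ with $\res\theta_j=df_j$. Comparing residues, we get
$$\kappa(f_j)=\theta_j\otimes\mathrm{id}_N.$$
Let $Q$ be the cokernel of $(\ev_{f_j})_j:\mathsf E^1\to(\mathsf E^0)^e$. Let $u_j\in Q$ be the image of the vector whose $j$-th entry is $\mathrm{id}_N$ and whose other entries are $0$. The image of $\gamma$ in
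$\Ht^1(\g^*(1)\otimes Q)$ is zero by the definition of $Q$. On the other hand, it is the element
$$\sum_j\theta_j\otimes u_j\in P\otimes Q=P(Q)\subset\Ht^1(\g^*(1)\otimes Q).$$
As the $\theta_j$ form a basis, all the $u_j$ are zero. In other words, there are $\gamma_i\in\mathsf E^1$ with $\ev_{f_j}(\gamma_i)=\delta_{ij}\,\mathrm{id}_N$.

The module $N$ has depth $1$ over the regular ring $A$ of dimension $e+1$, so it has projective dimension $e$. By Proposition \ref{prop:free}, it is free over $A/(f_1,\dots,f_e)$. It is not zero, and this ring acts on it through the surjections
$$A/(f_1,\dots,f_e)\to R\to\T.$$
So both are isomorphisms, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:1} and Corollary \ref{cor:2}]
The theorem follows from Theorem \ref{th:main} and Proposition \ref{prop:hyp}.

The cuspidal representations $\Pi_x$ in the proof of that proposition are tempered \cite[Theorem 2.1.1]{BLGGT}. So the discrete representations that occur in $H$ are essentially tempered outside $S$, and hence cuspidal. The unitary unramified principal series of
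$G(\Q_p)$ are irreducible, because the derived group of $\Gd$ is simply connected. So these representations, and in particular $\pi$, are generic outside $S$.

Given a lift $\rho$ as in the corollary, we may therefore enlarge $S$ so that $\rho$ is unramified outside $S\cup\{\ell\}$. Then $\rho$ is a point of $R=\T$, so it is one of the $\rho_x$ that occur in $W$. Finally, $H\otimes E$ is interior cohomology, so it is a subquotient of the intersection cohomology.
\end{proof}

\subsection{Ihara's lemma}

Wiles deduced the non-minimal case of his theorem from Ihara's lemma, by comparing congruence ideals with Euler factors \cite{W}. We run this comparison in the opposite direction.

\begin{proof}[Proof of Theorem \ref{th:3}]
We write $S$ for $S'$. Theorem \ref{th:1} applies to the sets $\emptyset$ and $S$. Let $R_\emptyset$, $H_\emptyset$ and $R_S$, $H_S$, $W_S$ be the corresponding objects, and let $\mathfrak a$ be the kernel of $R_S\to R_\emptyset$. We extend the scalars of the modules to $\Oo'$. As $\Wh$ is exact, it is enough to prove that the natural
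$R_S$-linear map $j:H_\emptyset\to W_S$ is injective modulo $\varpi$. Put
$$\Delta=\prod_{p\in S}\det\bigl(1-p^{-1}\Ad\rho_{R_\emptyset}(F_p)\bigr)\in R_\emptyset.$$

The projector onto the $\prod_{p\in S}G(\Z_p)$-invariants, multiplied by $\prod_{p\in S}|G(\Fi_p)|$, is a transfer map. So it gives an integral map $\phi:H_S\to H_\emptyset$. The integral $\int\phi(uw)\psi(u)^{-1}du$ defines an $R_S$-linear map
$\Phi:W_S\to H_\emptyset$. By \eqref{eq:LM2}, the composite $\Phi\circ j$ is $\Delta$ times a unit.

Write $R_S=A/(f)$ and $R_\emptyset=A/(f')$, where $f$ and $f'$ are regular sequences of length $e$, and let $\delta$ be the determinant of a matrix that expresses $f$ in terms of $f'$. By Wiebe's lemma, the annihilator of $\mathfrak a$ in $R_S$ is $(\delta)$, and the annihilator of $\delta$ is
$\mathfrak a$. We claim that $\delta$ and $\Delta$ generate the same ideal of $R_\emptyset$, and are not zero divisors.

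At $p\in S$, the deformation $\rho_{R_S}$ is tamely ramified. Let $y_p$ be the vector of the coordinates, in a chart of $\Gd$ centred at $1$, of the image of a generator of tame inertia. The entries of the $y_p$ generate $\mathfrak a$. The tame relation can be written $M_py_p=0$, with
$M_p\equiv\Ad\rho_{R_\emptyset}(F_p)^{-1}-p$ modulo $\mathfrak a$. So $\prod\det M_p$ kills $\mathfrak a$, and $\delta$ divides $\Delta$ in $R_\emptyset$.

To see that the quotient is a unit, it is enough to compare valuations at a point $x:R_\emptyset\to\Oo$. Let $\mathrm{Sel}_\emptyset\subset\mathrm{Sel}_S$ be the groups of derivations of $R_\emptyset$ and $R_S$ at $x$ with values in $E/\Oo$. They are finite, since these rings are reduced. Their orders are given by the Jacobian
determinants of $f'$ and $f$ at $x$, so the index is $|\Oo/\delta(x)|$. They are also Selmer groups of $\g_x\otimes E/\Oo$. The Selmer group of $\g_x^*(1)$ that is dual to $\mathrm{Sel}_\emptyset$ is the kernel of $\res$ on $P\otimes_x\Oo$, where $P$ is taken for the empty set. We have seen that this kernel is zero. By Poitou--Tate duality,
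$$\mathrm{Sel}_S/\mathrm{Sel}_\emptyset\simeq\prod_{p\in S}H^1(I_p,\g_x\otimes E/\Oo)^{F_p}.$$
So $\Delta(x)\neq0$, and this group has order $|\Oo/\Delta(x)|$. This holds for every $x$, and the claim follows.

As $W_S$ is free over $R_S$, multiplication by $\delta$ is an isomorphism from $W_S/\mathfrak a$ to $W_S[\mathfrak a]$, and the latter is a saturated submodule of $W_S$. The image of $j$ lies in it. So $j=\delta j_0$ for a map $j_0:H_\emptyset\to W_S/\mathfrak a$. The map $\Phi$ factors through
$W_S/\mathfrak a$, and $\delta\,\Phi j_0=\Phi j$ is $\Delta$ times a unit. By the claim, $\Phi j_0$ is an automorphism of $H_\emptyset$. Hence $j_0$ is injective modulo $\varpi$, and so is $j$.
\end{proof}

\end{document}
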